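\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title{Mahler's method for equations with derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mahler's method, algebraic independence, functional-differential equations, zero estimates}
\subjclass[2020]{Primary 11J91; Secondary 11J85, 12H05, 39A06}

\begin{abstract}
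We extend Mahler's method to linear equations that express $F(z)$ in terms of the series $F^{(j)}(z^{k^i})$ with $i\geqslant 1$. We prove the analogue of Nishioka's theorem: at all algebraic points of the unit disc outside a discrete set, the values of the solutions and their derivatives have the same transcendence degree as the functions. We also show that every value at an algebraic point of the disc is transcendental or lies in the field generated by the point and the coefficients. The main tool is a zero estimate for differential polynomials of unbounded order. As an example, we treat the recurrence $f(n)=nf(\lfloor n/2\rfloor)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k\geqslant 2$ be an integer and $K\subset\mathbb{C}$ a number field. We call $F(z)\in K[[z]]$ a {\em differential $k$-Mahler function} if it satisfies an equation
\begin{equation}\label{DME}
p_0(z)F(z)+\sum_{i=1}^{d}\sum_{j=0}^{s}p_{ij}(z)F^{(j)}(z^{k^i})=p(z),
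\end{equation}
where $p,p_0,p_{ij}\in K[z]$ and $p_0\neq 0$. Such a series converges near the origin and is meromorphic in the open unit disc (Lemma \ref{growth}). For $s=0$ these are the usual $k$-Mahler functions. Derivatives appear as soon as a divide-and-conquer recurrence has polynomial coefficients. For instance, if $f(0)=1$ and $f(n)=nf(\lfloor n/2\rfloor)$ for $n\geqslant 1$, then $F(z)=\sum_{n\geqslant0}f(n)z^n$ satisfies
\begin{equation}\label{ex}
F(z)=1+zF(z^2)+2z^2(1+z)F'(z^2).
\end{equation}

The arithmetic theory of the case $s=0$ began with Mahler \cite{M1929}. Its central result is the theorem of Nishioka \cite{N1990,N1996}: at a regular algebraic point, the values of a solution of a linear Mahler system have the same transcendence degree as the functions. Philippon \cite{P2015} and Adamczewski and Faverjon \cite{AF2017} showed that the relations between the values lift to relations between the functions, and it is proved in \cite{AF2017} that a value $F(\alpha)$ is transcendental or lies in $K(\alpha)$. For recent developments see \cite{AF2023,AF2026a,AF2026b}.

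In 1969, Mahler \cite{M1969} asked for extensions of his method to wider classes of functional equations. Varying transformations were taken up by Kubota \cite{K1977}, among others, and implicit equations by Nishioka \cite{N1982}. For equations with derivatives we know of results only in two special situations. The derivatives of an ordinary Mahler function satisfy an ordinary Mahler system, and lacunary solutions such as $\sum_{n\geqslant0}2^{n(n+1)/2}z^{2^n}$ are within reach of the Subspace Theorem \cite{CZ2002}. In this paper we treat all equations \eqref{DME}, with no restriction on $k$, $d$, $s$ or the coefficients.

\begin{theorem}\label{main}
Let $F_1,\ldots,F_m$ be differential $k$-Mahler functions. There is a finite set $\cE\subset\Qb\setminus\{0\}$ with the following property. If $\alpha$ is algebraic, $0<|\alpha|<1$, and $\alpha^{k^n}\notin\cE$ for all $n\geqslant0$, then the $F_i$ are holomorphic at $\alpha$, and for every $J\geqslant 0$,
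$$\trdeg_{\Qb}\{F_i^{(j)}(\alpha): i\leqslant m,\ j\leqslant J\}=\trdeg_{\Qb(z)}\{F_i^{(j)}(z): i\leqslant m,\ j\leqslant J\}.$$
\end{theorem}

The set $\cE$ does not depend on $J$, and it excludes only finitely many points from each compact subset of the disc. Our second result covers the excluded points too.

\begin{theorem}\label{dich}
Let $F(z)\in K[[z]]$ be a differential $k$-Mahler function, and let $\alpha$ be an algebraic number with $0<|\alpha|<1$ that is not a pole of $F$. Then $F(\alpha)$ is transcendental or belongs to $K(\alpha)$.
\end{theorem}

The difficulty is that \eqref{DME} does not close up into a finite system. After $n$ iterations, $F(\alpha)$ is expressed through about $sn$ derivatives at $\alpha^{k^n}$. Thus one cannot follow the usual plan of fixing an auxiliary function and letting $n$ tend to infinity. We construct a new auxiliary function for each $n$, and we make it vanish at $\alpha^{k^n}$ rather than to high order at $0$. This requires a zero estimate that is uniform in the number of derivatives.

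The rest of the paper has four sections. Section \ref{sec2} contains the zero estimate, and Section \ref{sec3} the auxiliary construction. In Section \ref{sec4} we transport relations along the orbit of $\alpha$ and prove both theorems. In Section \ref{sec5} we give some consequences. In particular, for the sequence in \eqref{ex}, the numbers $\sum_{n\geqslant0} n^jf(n)\alpha^n$, $j\geqslant0$, are algebraically independent for every algebraic $\alpha$ with $0<|\alpha|<1$.

\begin{remark}
Our zero estimate should be set beside that of Nishioka \cite[Theorem 4.3]{N1996}, which is much sharper but concerns a fixed finite system. Several of our tools are borrowed. Reduction by separants is due to Ritt \cite{R1950}, and counting monomials modulo a relation comes from the Siegel--Shidlovskii method. Lemma \ref{model} is a form of a standard structure theorem in differential algebra (see Tressl \cite{T2002}). Lemma \ref{regular}, and the passage from transcendence degrees to lifting, follow the treatment of the case $s=0$ in \cite{AF2017,P2015}.
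\end{remark}

\section{A zero estimate for differential Mahler functions}\label{sec2}

We first put the equations in a normal form. Write $\theta=z\,\mathrm{d}/\mathrm{d}z$. If $F$ satisfies \eqref{DME}, then the vector $\mathbf{F}=(F(z^{k^i}))_{0\leqslant i<d}$ satisfies
$$\mathbf{F}(z)=\mathbf{a}(z)+\sum_{j=0}^sA_j(z)(\theta^j\mathbf{F})(z^k),$$
with a vector $\mathbf{a}$ and matrices $A_j$ over $K(z)$. For several functions we take the direct sum of these systems. Now write $\mathbf{F}$ as a polynomial vector plus $z^hu$, where $u$ is a vector of power series. Then $u$ satisfies a system of the same shape, whose matrices are $z^{(k-1)h}$ times integer combinations of the $A_j$. For large $h$ these have no pole at $0$, and hence neither has the inhomogeneous term. So $u=(u_1,\ldots,u_r)\in K[[z]]^r$ satisfies
\begin{equation}\label{sys}
q(z)u(z)=b(z)+\sum_{j=0}^sB_j(z)(\theta^ju)(z^k),\qquad q(0)=1,
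\end{equation}
where the scalar $q$, the vector $b$ and the matrices $B_j$ have entries in $K[z]$. We fix such a system, and we allow all constants to depend on it.

Let $g_J$ be the vector with entries $1$ and $\theta^ju_a$, for $1\leqslant a\leqslant r$ and $0\leqslant j\leqslant J$. Differentiating \eqref{sys} gives
\begin{equation}\label{jets}
q(z)^{J+1}g_J(z)=M_J(z)g_{J+s}(z^k),
\end{equation}
where $M_J$ is a rectangular matrix over $K[z]$ of degree $O(J+1)$.

We work with polynomials $R$ over $\Qb$ in $z$ and variables $X_{a,j}$, where $1\leqslant a\leqslant r$ and $j\geqslant0$. The derivation $\theta$ acts on them by $\theta z=z$ and $\theta X_{a,j}=X_{a,j+1}$. The {\em complexity} of $R$ is the larger of its total degree and the greatest $j$ for which some $X_{a,j}$ occurs. Let $R(u)$ be the series obtained by putting $X_{a,j}=\theta^ju_a$, and let $v(R)$ be its order of vanishing at $0$, possibly infinite. Then $v(RR')=v(R)+v(R')$ and $v(\theta R)\geqslant v(R)$.

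The functional equation enters the zero estimate only through the next lemma.

\begin{lemma}\label{descent}
Suppose that $R$ has complexity at most $L$, where $L\geqslant1$, and that $v(R)=\omega<\infty$. For each $n\geqslant 0$ there is a polynomial $R^{[n]}$ of complexity $O((L+n)^3)$ with $v(R^{[n]})=\lfloor\omega/k^n\rfloor$.
\end{lemma}

\begin{proof}
Suppose that $R$ has degree at most $L$ in the $X_{a,j}$ and involves only $j\leqslant J$. Substituting \eqref{jets} and sorting the powers of $z$ modulo $k$, we obtain
$$q(z)^{(J+1)L}R(u)(z)=\sum_{i=0}^{k-1}z^iR_i(u)(z^k).$$
Each $R_i$ has degree at most $L$ in the $X_{a,j}$ and involves only $j\leqslant J+s$. Its degree in $z$ exceeds that of $R$ by at most $O((J+1)L)$. The summands on the right are supported on different residue classes, so $v(R_i)=\lfloor\omega/k\rfloor$ for $i\equiv\omega\pmod k$. Now repeat this step $n$ times.
\end{proof}

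Thus one polynomial of very large order produces polynomials of many different orders, and their products produce exponentially many more. On the other hand, a polynomial of large order behaves like a differential equation, and this leaves too little room for all of these products.

\begin{proposition}\label{zero}
There is a constant $C$ such that, if $R$ has complexity at most $L$, where $L\geqslant 2$, and $R(u)\neq0$, then $v(R)\leqslant\exp(L^C)$.
\end{proposition}

\begin{proof}
We may assume that $L$ is large. Put $\omega=v(R)$ and define
$$L_0=L,\qquad L_{i+1}=L_i^{100},\qquad t_0=\omega,\qquad t_{i+1}=k^{-L_i^4}t_i.$$
It is enough to prove that $t_{r+1}<L_{r+1}$. Suppose that $t_{r+1}\geqslant L_{r+1}$.

\smallskip
{\em Step 1: choice of a scale.} For $I\subseteq\{1,\ldots,r\}$, an {\em $I$-polynomial} is a polynomial in $z$ and the $X_{a,j}$ with $a\in I$. For $0\leqslant i\leqslant r+1$, call $I$ {\em $i$-free} if every nonzero $I$-polynomial $P$ of complexity at most $L_i$ has $v(P)\leqslant t_i$. The empty set is $i$-free because $t_i\geqslant L_i$, and an $(i+1)$-free set is $i$-free. The greatest cardinality of an $i$-free set is therefore a nonincreasing function of $i$ with values in $\{0,\ldots,r\}$. Hence, for some $i\leqslant r$, there is an $(i+1)$-free set $I$ that is maximal among the $i$-free sets. Put $\ell=L_i$.

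For each $a\notin I$ there is a nonzero $(I\cup\{a\})$-polynomial of complexity at most $\ell$ with $v>t_i$. Take its partial derivative with respect to the highest variable $X_{a,j}$ that occurs in it, and repeat until no $X_{a,j}$ is left. This gives a chain of at most $\ell+1$ nonzero polynomials. The last is an $I$-polynomial, so it has $v\leqslant t_{i+1}$.

The chains have at most $r(\ell+1)<\ell^2$ members in all. So we can choose $\tau=k^{\beta\ell^2}t_{i+1}$, with an integer $0\leqslant\beta<\ell^2$, such that no member satisfies $\tau<v\leqslant k^{\ell^2}\tau$. Note that $k^{\ell^2}\tau\leqslant t_i$. The chain for $a$ therefore has consecutive members $P_a$ and $S_a=\partial P_a/\partial X_{a,j_a}$ with
$$v(P_a)>k^{\ell^2}\tau,\qquad v(S_a)\leqslant\tau.$$
Here $X_{a,j_a}$ is the highest variable with first index $a$ in $P_a$. Put $S=\prod_{a\notin I}S_a$, and let $\mathfrak{a}$ be the ideal generated by all $\theta^hP_a$ with $a\notin I$ and $h\geqslant 0$. Every element of $\mathfrak{a}$ has $v>k^{\ell^2}\tau$. (If $I=\{1,\ldots,r\}$, then $S=1$ and $\mathfrak{a}=0$.)

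\smallskip
{\em Step 2: many different orders.} Let $H=\lfloor\ell^2/2\rfloor$. Choose $n_0$ so that $\omega_0=\omega/k^{n_0}$ lies in $[4\tau,4k\tau)$. Since $k^{\ell^2}\leqslant\omega/\tau\leqslant k^{2\ell^4}$, we have $H\leqslant n_0\leqslant 2\ell^4$. For $\sigma\subseteq\{0,\ldots,H-1\}$ put
$$Q_\sigma=\prod_{h\in\sigma}R^{[n_0-h]}.$$
By Lemma \ref{descent}, $Q_\sigma$ has complexity at most $\ell^{15}$, and
$$v(Q_\sigma)=\sum_{h\in\sigma}\lfloor k^h\omega_0\rfloor\leqslant 4k^{H+1}\tau.$$
Any two of these $2^H$ numbers differ by at least $\omega_0-H$. This exceeds $\tau$, because $\tau\geqslant t_{r+1}\geqslant L_{r+1}\geqslant H$.

\smallskip
{\em Step 3: reduction.} Call a polynomial {\em reduced} if it involves no $X_{a,j}$ with $a\notin I$ and $j>j_a$. We claim that, for $a\notin I$ and $h\geqslant1$,
\begin{equation}\label{ritt}
S_a^{2h-1}X_{a,j_a+h}\equiv W_{a,h}\pmod{\mathfrak{a}},
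\end{equation}
where $W_{a,h}$ is a reduced $(I\cup\{a\})$-polynomial of complexity at most $2h\ell$. For $h=1$ this is the congruence $\theta P_a\equiv 0$. It follows that, for every reduced $(I\cup\{a\})$-polynomial $W$, the product $S_a\theta W$ is congruent to a reduced one of degree at most $\deg W+\ell$. Applying $\theta$ to \eqref{ritt} and multiplying by $S_a^2$ gives
$$S_a^{2h+1}X_{a,j_a+h+1}\equiv S_a(S_a\theta W_{a,h})-(2h-1)(S_a\theta S_a)W_{a,h},$$
and the claim follows by induction. With $N=2\ell^{30}$, each $S^NQ_\sigma$ is therefore congruent modulo $\mathfrak{a}$ to a reduced polynomial $\widetilde Q_\sigma$ of complexity at most $\lambda:=\ell^{32}$.

\smallskip
{\em Step 4: counting.} Consider the variables $z$ and $X_{a,j}$ with $a\in I$ and $j\leqslant\lambda$. Let $\nu\leqslant r(\lambda+1)+1$ be their number. We look for polynomials $c_\sigma$ in these variables, of degree less than $\nu\lambda$ in each, with $\sum_\sigma c_\sigma\widetilde Q_\sigma=0$. There are $2^H(\nu\lambda)^\nu$ unknown coefficients. At most $r(\ell+1)$ other variables occur in the $\widetilde Q_\sigma$, so the number of linear equations is at most
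$$((\nu+1)\lambda)^\nu(\lambda+1)^{r(\ell+1)}\leqslant3(\nu\lambda)^\nu(\lambda+1)^{r(\ell+1)}<2^H(\nu\lambda)^\nu.$$
Hence there is a nontrivial solution. The $c_\sigma$ have complexity at most $\nu^2\lambda\leqslant L_{i+1}$, so each nonzero $c_\sigma$ has $v(c_\sigma)\leqslant t_{i+1}\leqslant\tau$. By Step 2, the nonzero terms $c_\sigma Q_\sigma$ have distinct finite orders. Therefore
$$v\Big(S^N\sum_\sigma c_\sigma Q_\sigma\Big)\leqslant(rN+1+4k^{H+1})\tau\leqslant k^{\ell^2}\tau.$$
But this polynomial lies in $\mathfrak{a}$, which contradicts Step 1.
\end{proof}

\section{Non-vanishing near the origin}\label{sec3}

The {\em size} of a finite subset of $K$ is the least $h\geqslant0$ such that the subset has a common denominator at most $e^h$ and all conjugates of its elements have modulus at most $e^h$. The size of a polynomial or matrix is that of its set of coefficients. We use two standard facts. First, if $\gamma\neq0$ has size $h$, then $1/\gamma$ has size at most $2[K:\mathbb{Q}]h$. In particular,
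\begin{equation}\label{liou}
|\gamma|\geqslant\exp(-2[K:\mathbb{Q}]h).
\end{equation}
Second, consider integer polynomials of degree at most $D$ whose coefficients have absolute sum at most $\Lambda$. Their values on a set of size $h$ form a set of size at most $Dh+\log\Lambda$.

The coefficients of $u$ may grow exponentially. After multiplication by
$$\Pi_J(z)=\prod_{i\geqslant0}q(z^{k^i})^{J+si+1}$$
they grow much more slowly.

\begin{lemma}\label{growth}
The coefficients of $1,z,\ldots,z^t$ in $\Pi_Jg_J$ form a set of size $O((J+\log(t+2))^3)$. Consequently the $u_a$ are meromorphic in the open unit disc, and holomorphic at each point $\alpha$ of the disc with $q(\alpha^{k^i})\neq0$ for all $i\geqslant0$.
\end{lemma}

\begin{proof}
We have $\Pi_J(z)=q(z)^{J+1}\Pi_{J+s}(z^k)$. By \eqref{jets}, the vectors $U_J=\Pi_Jg_J$ satisfy $U_J(z)=M_J(z)U_{J+s}(z^k)$. If $n\geqslant1$ is least with $k^n>t$, then
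$$U_J(z)\equiv M_J(z)M_{J+s}(z^k)\cdots M_{J+(n-1)s}(z^{k^{n-1}})U_{J+ns}(0)\pmod{z^{t+1}}.$$
The entries of $U_{J+ns}(0)$ are $0$, $1$ and the $u_a(0)$. By Leibniz's rule, these $n$ matrices together have size $O((J+n)^2)$, and each has $O((J+n)^3)$ nonzero coefficients. This gives the bound. It follows that $U_J$, like $\Pi_J$, is holomorphic in the disc.
\end{proof}

We now show that algebraically independent functions satisfy no relation of moderate size at $\alpha^{k^n}$, even if their number grows with $n$.

\begin{proposition}\label{nonvan}
Fix $\kappa\geqslant 1$ and $\alpha\in K$ with $0<|\alpha|<1$. The following holds for all large $n$. Let $y_1,\ldots,y_m$ be algebraically independent over $\Qb(z)$, each of the form $\theta^ju_a$ with $j\leqslant n^\kappa$. Let $P\in K[Z_1,\ldots,Z_m]$ be nonzero, of degree at most $n^\kappa$ and size at most $n^\kappa k^n$. Then
$$P\big(y_1(\alpha^{k^n}),\ldots,y_m(\alpha^{k^n})\big)\neq0.$$
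\end{proposition}

\begin{proof}
In this proof, constants may also depend on $K$, $\alpha$ and $\kappa$. Put $x=\alpha^{k^n}$. For large $n$ we have $|x|\leqslant1/2$, and the $u_a$ are holomorphic at $x$. Suppose that $P(y(x))=0$, and let $e=\deg P\geqslant1$. Note that $m=n^{O(1)}$.

The top homogeneous part of $P$ is nonzero at some integer point $(1,b_2,\ldots,b_m)$ with $0\leqslant b_i\leqslant e$. Replace $y_i$ by $y_i-b_iy_1$ for $i\geqslant2$, change $P$ accordingly, and divide it by its coefficient of $Z_1^e$. Now $P$ has total degree $e$, is monic of degree $e$ in $Z_1$, and has size $n^{O(1)}k^n$.

Put $D=nme$. There are $M=\binom{D+m}{m}$ monomials $\mu$ of degree at most $D$ in the $Z_i$. Their remainders on division by $P$, with respect to $Z_1$, have total degree at most $D$ and degree less than $e$ in $Z_1$. So the number of monomials that occur in the remainders is at most
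$$e\binom{D+m-1}{m-1}=\frac{em}{D+m}M\leqslant\frac Mn.$$
Each division takes at most $D$ rounds. Hence there is a positive integer $\delta=n^{O(1)}$ such that the remainders together have size at most $\delta k^n$.

We look for a nonzero polynomial
$$R(z,Z)=\sum_{0\leqslant i<\delta}\sum_\mu\rho_{i,\mu}z^i\mu,\qquad\rho_{i,\mu}\in\mathbb{Z},$$
such that $P$ divides $R(x,Z)$. Clear a denominator and expand in an integral basis of $K$. The condition becomes a system of at most $M'=[K:\mathbb{Q}]M/n$ linear equations in $\delta M$ unknowns, with integer coefficients bounded by $\exp(O(\delta k^n))$. Siegel's lemma gives a nonzero solution with
$$\log\max|\rho_{i,\mu}|\leqslant\frac{M'}{\delta M-M'}\big(\log(\delta M)+O(\delta k^n)\big)=O(k^n/n).$$

With $J=\lfloor n^\kappa\rfloor$, put
$$G(z)=\Pi_J(z)^DR(z,y(z))=\sum_{t\geqslant0}\gamma_tz^t.$$
This series converges in the unit disc, and $G(x)=0$. It is not zero, because the $y_i$ are algebraically independent. By Proposition \ref{zero}, its order $t_0$ at the origin is at most $\exp(n^{O(1)})$. By Lemma \ref{growth}, $\gamma_t$ has size at most $O(k^n/n)+(n+\log(t+2))^{O(1)}$. Thus \eqref{liou} gives $|\gamma_{t_0}|\geqslant\exp(-O(k^n/n))$. On the other hand, $G(x)=0$ gives
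$$|\gamma_{t_0}|\leqslant|x|\sum_{i\geqslant1}2^{1-i}|\gamma_{t_0+i}|\leqslant|\alpha|^{k^n}\exp(O(k^n/n)).$$
The two bounds are incompatible for large $n$.
\end{proof}

\section{Algebraic relations between values}\label{sec4}

By \eqref{jets}, a relation at $\alpha$ yields a relation at $\alpha^{k^n}$. To apply Proposition \ref{nonvan}, we must make sure that a nontrivial relation stays nontrivial, and we must rewrite it in terms of algebraically independent functions.

By a {\em differential algebra} we mean a $\Qb[z]$-subalgebra of $\Qb((z))$ generated by finitely many series $w_1,\ldots,w_l$ and all the $\theta^jw_i$. A {\em standard basis} of a $\theta$-stable field containing $\Qb(z)$ is a transcendence basis over $\Qb(z)$ that is the union of a finite set and finitely many full sequences $y,\theta y,\theta^2y,\ldots$.

\begin{lemma}\label{model}
Let $\cA$ be the differential algebra generated by $w_1,\ldots,w_l$, and let $\cF$ be its field of fractions. Let $Y_0\subset\cA$ be a standard basis of a $\theta$-stable field $\cF_0$ with $\Qb(z)\subseteq\cF_0\subseteq\cF$.
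\begin{enumerate}
\item[(a)] Some of the $\theta^jw_i$ complete $Y_0$ to a standard basis $Y$ of $\cF$. There are $\eta\in\cA$, integral over $\Qb[z,Y]$, and a nonzero $S\in\Qb[z,Y]$ such that $Sw_i$, $S\theta\eta$ and $S\theta y$ lie in $\Qb[z,Y,\eta]$ for all $i$ and all $y\in Y$. In particular, $\cA[1/S]=\Qb[z,Y,\eta,1/S]$.
\item[(b)] For all but finitely many $\alpha\in\Qb$, we have $\Qb[Y]\cap(z-\alpha)\cA[1/S]=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the $\theta^jw_i$ by increasing $j$, and for equal $j$ by increasing $i$. Keep a term if it is transcendental over the field generated by $\cF_0$ and the earlier terms. If $\theta^jw_i$ is discarded, then so is $\theta^{j+1}w_i$, as one sees by differentiating its minimal equation. So the terms kept complete $Y_0$ to a standard basis $Y$.

Let $\cG$ be the $\theta$-stable field generated over $\Qb(z)$ by the full sequences in $Y$. Then $\cF$ has finite transcendence degree over $\cG$. For each $i$, some $\theta^jw_i$ is therefore algebraic over $\cG(w_i,\ldots,\theta^{j-1}w_i)$, and all higher derivatives lie in $\cG(w_i,\ldots,\theta^jw_i)$. Thus $\cF$ is finitely generated over $\cG$, and hence finite over $\Qb(z,Y)$. Let $\eta$ be a primitive element, multiplied by an element of $\Qb[z,Y]$ so that it lies in $\cA$ and is integral. Since $\theta y\in Y$ for all but finitely many $y\in Y$, there is a common denominator $S$ as in (a).

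The ring $\cA[1/S]$ is free over $\Qb[z,Y,1/S]$, with a basis $1,\eta,\eta^2,\ldots$. So if $P\in\Qb[Y]$ lies in $(z-\alpha)\cA[1/S]$, then $z-\alpha$ divides some $S^hP$ in the polynomial ring $\Qb[z,Y]$. This forces $P=0$ unless $z-\alpha$ divides $S$.
\end{proof}

From now on, $\cA$ is the differential algebra generated by $u_1,\ldots,u_r$, and $\cF$, $Y$, $\eta$, $S$ are given by Lemma \ref{model} with $\cF_0=\Qb(z)$. Thus $Y$ consists of some of the $\theta^ju_a$. Replacing $S$ by the product of its conjugates over $K$, we assume that $S\in K[z,Y]$. Put $\cB=\cA[1/S]$, which is again a differential algebra. Let $\Psi(z,Y,T)\in\Qb[z,Y][T]$ be the monic minimal polynomial of $\eta$.

\begin{lemma}\label{regular}
The field $\Qb(z)$ is algebraically closed in $\cF$. For all but finitely many $\alpha\in\Qb$, the polynomial $\Psi(\alpha,Y,T)$ is irreducible.
\end{lemma}

\begin{proof}
Let $\cK$ be the algebraic closure of $\Qb(z)$ in $\cF$. Its degree over $\Qb(z)$ equals $[\cK(Y):\Qb(z,Y)]$, so it is finite, say $\cK=\Qb(z,h)$. By \eqref{jets}, $\cF$ lies in the field generated by $z$ and the series $w(z^k)$ with $w\in\cF$. Hence $h=\sum_{i=0}^{k-1}z^ih_i(z^k)$ with $h_i\in\cF$. Each $z^ih_i(z^k)$ is a linear combination of the $h(\zeta z)$ with $\zeta^k=1$, so $h_i\in\cK$. Therefore $\cK\subseteq\Qb(z,h(z^k))$.

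Comparing degrees, we see that these fields are equal, and that the minimal polynomial of $h(z^k)$ is obtained from that of $h$ by substituting $z^k$ for $z$. So every $k$th root of a finite nonzero branch point of $\cK$ is again a branch point. As there are finitely many branch points, $\cK$ is ramified at most over $0$ and $\infty$. Thus $\cK=\Qb(z^{1/e})$ for some $e$, and $e=1$ because $\cK\subset\Qb((z))$.

It follows that $\Psi$, as a polynomial in $T$ and finitely many variables from $Y$, is irreducible over the algebraic closure of $\Qb(z)$. By the Bertini--Noether theorem, it stays irreducible under all but finitely many specializations of $z$.
\end{proof}

In the next two lemmas, $P$ is a polynomial over $\Qb$ in the $X_{a,j}$ alone. We regard it as a trivial relation at $\alpha$ if $P(u)\in(z-\alpha)\cB$.

\begin{lemma}\label{norm}
Suppose that $\Psi(\alpha,Y,T)$ is irreducible and that $P(u)\notin(z-\alpha)\cB$. Then $P(u)\cA+(z-\alpha)\cA$ contains a nonzero element $P^*$ of $\Qb[Y]$.

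Moreover, fix a sufficiently large number field containing $\alpha$ and the coefficients of $P$. If $P$ has complexity at most $L$, and $\alpha$ and $P$ have size at most $h$, where $L,h\geqslant2$, then $P^*$ can be taken over this field, with complexity $L^{O(1)}$ and size $L^{O(1)}h$.
\end{lemma}

\begin{proof}
By Lemma \ref{model}(a), the derivation $S\theta$ lifts to a derivation $\partial$ of $\Qb[z,Y,T]$, where $T$ stands for $\eta$. The images of the variables have bounded degree and size, and coefficients in a fixed number field. We have
$$\theta(W/S^i)=(S\,\partial W-iW\partial S)/S^{i+2}.$$
By induction, $\theta^ju_a=W_{a,j}(z,Y,\eta)/S^{2j+1}$, where $W_{a,j}$ has degree $O(j+1)$ and size $(j+2)^{O(1)}$, and involves only derivatives of order at most $j+O(1)$. With $N=L(2L+1)$ we obtain $S^NP(u)=W(z,Y,\eta)$, where $W$ has complexity $L^{O(1)}$ and size $L^{O(1)}h$.

Modulo $(z-\alpha)\cA$ we have $\Psi(\alpha,Y,\eta)\equiv0$ and $W(\alpha,Y,\eta)\equiv S^NP(u)$. The hypothesis on $P$ thus shows that $\Psi(\alpha,Y,T)$ does not divide $W(\alpha,Y,T)$. Since $\Psi(\alpha,Y,T)$ is irreducible and monic in $T$, their resultant $P^*$ with respect to $T$ is nonzero. It lies in the ideal that they generate, and putting $T=\eta$ gives the first assertion. The bounds follow from the Sylvester determinant, which has order $L^{O(1)}$.
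\end{proof}

If $q(\alpha)\neq0$, let $\Phi_\alpha P$ be obtained from $P$ by replacing each $X_{a,j}$ by the affine form given by the corresponding row of $q(\alpha)^{-J-1}M_J(\alpha)$. By \eqref{jets},
\begin{equation}\label{step}
P(u)(\alpha)=(\Phi_\alpha P)(u)(\alpha^k)
\end{equation}
whenever $|\alpha|<1$ and the $u_a$ are holomorphic at $\alpha^k$.

\begin{lemma}\label{transport}
For all but finitely many $\alpha\in\Qb$, and for all $P$, if $P(u)\notin(z-\alpha)\cB$ then $(\Phi_\alpha P)(u)\notin(z-\alpha^k)\cB$.
\end{lemma}

\begin{proof}
Let $\cA'$ be the differential algebra generated by $1/q$ and the series $w(z^k)$ with $w\in\cB$. By \eqref{jets}, it contains $\cA$. By Lemma \ref{model}(b), applied to $\cA'$ and the standard basis $Y$ of $\cF$, we may assume that $\Qb[Y]\cap(z-\alpha)\cA'=\{0\}$. We may also assume that $q(\alpha)\neq0$ and that $\Psi(\alpha,Y,T)$ is irreducible. These conditions do not depend on $P$.

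By \eqref{jets}, $P(u)(z)\equiv(\Phi_\alpha P)(u)(z^k)$ modulo $(z-\alpha)\cA'$. Suppose that $(\Phi_\alpha P)(u)$ lies in $(z-\alpha^k)\cB$. Since $z-\alpha$ divides $z^k-\alpha^k$, we get $P(u)\in(z-\alpha)\cA'$. Then the nonzero polynomial $P^*$ of Lemma \ref{norm} lies in $(z-\alpha)\cA'$, a contradiction.
\end{proof}

Let $\cE_0$ be the finite set of nonzero points that are zeros of $q$ or are excluded in Lemma \ref{model}(b) for $\cA$, in Lemma \ref{regular}, or in Lemma \ref{transport}. Call an algebraic number $\alpha$ {\em regular} if $0<|\alpha|<1$ and no $\alpha^{k^n}$ lies in $\cE_0$. All elements of $\cA$ are holomorphic at regular points. We can now show that every relation at such a point is trivial.

\begin{proposition}\label{kernel}
If $\alpha$ is regular and $w\in\cA$ satisfies $w(\alpha)=0$, then $w\in(z-\alpha)\cB$.
\end{proposition}

\begin{proof}
Suppose that $w\notin(z-\alpha)\cB$. Write $w\equiv P_0(u)$ modulo $(z-\alpha)\cA$, with $P_0$ free of $z$. Put $\alpha_n=\alpha^{k^n}$ and $P_{n+1}=\Phi_{\alpha_n}P_n$. By \eqref{step} and Lemma \ref{transport}, for every $n$ we have
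$$P_n(u)(\alpha_n)=0,\qquad P_n(u)\notin(z-\alpha_n)\cB.$$
The degree of $P_n$ is at most that of $P_0$, and its complexity is $O(n)$. The first $n$ substitutions together have size $n^{O(1)}k^n$, so the same is true of $P_n$.

Lemma \ref{norm} now gives nonzero polynomials $P_n^*$ in the functions of $Y$, with coefficients in a fixed number field, of complexity $n^{O(1)}$ and size $n^{O(1)}k^n$. Since $P_n^*\in P_n(u)\cA+(z-\alpha_n)\cA$, it vanishes at $z=\alpha_n$. For large $n$ this contradicts Proposition \ref{nonvan}, applied over that number field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the system \eqref{sys} attached to $F_1,\ldots,F_m$, so that each $F_i$ lies in $\cA$. Choose a standard basis $Y_0$ of the field generated over $\Qb(z)$ by the $\theta^jF_i$, using the procedure in the proof of Lemma \ref{model}. For each $J$, the members of $Y_0$ with $j\leqslant J$ form a transcendence basis of the field generated by the $\theta^jF_i$ with $j\leqslant J$. By Lemma \ref{model}(b), applied to $\cB$ and $Y_0$, we have $\Qb[Y_0]\cap(z-\alpha)\cB=\{0\}$ outside a finite set of $\alpha$. Let $\cE$ be the union of $\cE_0$ and the nonzero points of this set.

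If $\alpha$ is as in the theorem, then Proposition \ref{kernel} shows that the values of $Y_0$ at $\alpha$ are algebraically independent. Since $\alpha\neq0$, we may pass freely between the $\theta^jF_i$ and the $F_i^{(j)}$. This proves that the left-hand side in the theorem is at least the right-hand side. Conversely, an algebraic relation over $\Qb[z]$ between some of the functions, divided by a suitable power of $z-\alpha$, specializes to a nonzero relation between their values. This gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Take the system \eqref{sys} attached to $F$. For large $n$, the point $\beta=\alpha^{k^n}$ is regular. By iterating \eqref{jets}, write $F(z)$ as a $K(z)$-linear combination of the entries of $g_{ns}(z^{k^n})$. Compare the constant terms of the Laurent expansions at $z=\alpha$. This gives $F(\alpha)=w(\beta)$, where $w$ is a $K(\alpha)$-linear combination of $1$ and finitely many $\theta^ju_a$.

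Suppose that $\xi=F(\alpha)$ is algebraic. Then $w-\xi\in(z-\beta)\cB$ by Proposition \ref{kernel}. Let $\sigma\in\mathrm{Gal}(\Qb/K(\alpha))$ act on the coefficients of Laurent series. It fixes $w$, $\beta$, $S$ and the $u_a$, so it preserves $\cB$, and $w-\sigma(\xi)\in(z-\beta)\cB$. Hence the constant $\xi-\sigma(\xi)$ lies in $(z-\beta)\cB$, and it is zero by Lemma \ref{model}(b). Therefore $\xi\in K(\alpha)$.
\end{proof}

\section{Consequences, examples and remarks}\label{sec5}

By Lemma \ref{regular}, a differential Mahler function is rational or transcendental. So Theorem \ref{main} shows that an irrational one takes algebraic values at only finitely many algebraic points of each compact subset of the disc. We also obtain a lifting theorem.

\begin{corollary}\label{lift}
For fixed $J$, the set $\cE$ in Theorem \ref{main} can be chosen so that every polynomial relation over $\Qb$ between the numbers $F_i^{(j)}(\alpha)$, $j\leqslant J$, is the specialization at $z=\alpha$ of a relation over $\Qb[z]$ between the corresponding functions.
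\end{corollary}

\begin{proof}
Let $\mathcal{R}$ be the $\Qb[z]$-algebra generated by these functions, and let $t$ be their transcendence degree over $\Qb(z)$. By Lemma \ref{regular}, the generic fibre of $\mathcal{R}$ over $\Qb[z]$ is geometrically integral. Hence all but finitely many fibres $\mathcal{R}/(z-\alpha)\mathcal{R}$ are domains \cite[Th\'eor\`eme 9.7.7]{EGA}, of dimension $t$. By Theorem \ref{main}, evaluation at $\alpha$ maps such a fibre onto a domain of dimension $t$, so it is injective. Thus a relation $P$ between the values gives an identity $P(F_i^{(j)})=(z-\alpha)Q(z,F_i^{(j)})$, and $P-(z-\alpha)Q$ is the required relation.
\end{proof}

For a scalar equation the exceptional set can be made explicit, provided that the solution satisfies no algebraic differential equation.

\begin{corollary}\label{scalar}
Suppose that $r=1$ in \eqref{sys} and that $u,\theta u,\theta^2u,\ldots$ are algebraically independent over $\Qb(z)$. Let $\alpha$ be algebraic, with $0<|\alpha|<1$, and suppose that $qB_s$ vanishes at no point $\alpha^{k^n}$. Then the numbers $(\theta^ju)(\alpha)$, $j\geqslant0$, are algebraically independent.
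\end{corollary}

\begin{proof}
For $x=\alpha^{k^n}$, the substitution $\Phi_x$ sends $X_{1,j}$ to $k^j(B_s(x)/q(x))X_{1,j+s}$ plus lower terms. It is therefore injective. A nonzero relation $P_0$ at $\alpha$ thus gives nonzero relations $P_n$ at $\alpha^{k^n}$, bounded as in the proof of Proposition \ref{kernel}. This contradicts Proposition \ref{nonvan}.
\end{proof}

\begin{example}
Consider the series
$$F(z)=1+z+2z^2+3z^3+8z^4+10z^5+18z^6+21z^7+64z^8+\cdots$$
from \eqref{ex}, whose coefficients are $f(n)=\prod_{2^i\leqslant n}\lfloor n/2^i\rfloor$. We show that {\em for every algebraic $\alpha$ with $0<|\alpha|<1$, the numbers
$$\sum_{n\geqslant0}n^jf(n)\alpha^n,\qquad j=0,1,2,\ldots,$$
are algebraically independent.} The equation has the form \eqref{sys} with $q=1$, $s=1$ and $B_1=2(1+z)$. By Corollary \ref{scalar}, we need only show that $F$ satisfies no algebraic differential equation.

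Suppose that it does. Then the field $\cF$ generated by the $\theta^jF$ has finite transcendence degree $t$ over $\Qb(z)$. The series $F$ has radius of convergence $1$ and $f(2^j)=2^{j(j+1)/2}$, so it is not rational. Hence $t\geqslant1$ by Lemma \ref{regular}.

Put $G(z)=F(z^2)$, so that $F=1+NG$ with $N=\theta\circ(1+z)$. The field $\cF'$ generated over $\Qb(z)$ by the $\theta^jG$ contains $\cF$ and also has transcendence degree $t$. Its module of differentials over $\Qb(z)$ is an $\cF'[\theta]$-module of dimension $t$, and each of $\mathrm{d}F$ and $\mathrm{d}G$ generates it. Let $\cL\in\cF[\theta]$ be an operator of order $t$ that annihilates $\mathrm{d}F$. The change of variable $z\mapsto z^2$ turns it into an operator $\cL'$ that generates the annihilator of $\mathrm{d}G$. We have $\mathrm{d}F=N\,\mathrm{d}G$, and $\mathrm{d}G=N'\,\mathrm{d}F$ for some $N'\in\cF'[\theta]$. So $\cL N$ and $N'N-1$ are left multiples of $\cL'$. It follows that
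$$y(z)\longmapsto\theta\big((1+z)y(z^2)\big)$$
is an injective endomorphism of the $t$-dimensional space of formal solutions of $\cL$ at $0$. Let $y$ be an eigenvector, with eigenvalue $\mu\neq0$.

By the formal theory of linear differential equations \cite[Chapter 3]{PS2003}, $y$ is a sum of terms $e^{p}z^\lambda c(\log z)$. Here the $c$ are polynomials, $p$ ranges over a finite set of polynomials without constant term in a root of $1/z$, and only finitely many $\lambda$ have real part below any given bound. Our map replaces $p(z)$ by $p(z^2)$. So there is no nonzero $p$ of least degree, and only $p=0$ occurs. With $\ell=\log z$, the map sends $z^\lambda c(\ell)$ to
$$z^{2\lambda}\Big(2\lambda+\frac{\mathrm{d}}{\mathrm{d}\ell}\Big)c(2\ell)+z^{2\lambda+1}\Big(2\lambda+1+\frac{\mathrm{d}}{\mathrm{d}\ell}\Big)c(2\ell).$$
Let $\rho$ be the least real part of an exponent of $y$. Then $\rho\geqslant2\rho$. If $\rho<0$, the image has a nonzero term whose exponent has real part $2\rho<\rho$, which is impossible. So $\rho=0$. The exponents with real part $0$ form a finite set in which each member is twice a member, so this set is $\{0\}$. The corresponding polynomial $c\neq0$ satisfies $\mu c(\ell)=2c'(2\ell)$, and comparing degrees gives a contradiction.
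\end{example}

\begin{remark}
The series in this example is not an ordinary $2$-Mahler function. For such a function, the series obtained by repeatedly extracting the coefficients of even index span a finite-dimensional space over $\Qb(z)$. Here they have the form $1+c_j\theta^jF$ with $c_j\neq0$, and so they are linearly independent.
\end{remark}

We close with the limits of these results. Exceptional points do occur: the function $(1-2z)F(z)$ satisfies an equation \eqref{DME} and vanishes at $1/2$. The unsubstituted term of \eqref{DME} has to be free of derivatives, since otherwise every solution of a linear differential equation over $K(z)$ would be admitted, and $\sqrt{1+z}$ would contradict Theorem \ref{dich}. Finally, we do not treat nonlinear equations with derivatives. For these the degrees in Lemma \ref{descent} can grow exponentially, and our proof of Proposition \ref{zero} does not apply.

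\end{document}
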